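\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\E}{\mc E}
\newcommand{\G}{\mc G}
\newcommand{\cF}{\mc F}
\newcommand{\cO}{\mc O}
\newcommand{\p}{\mathfrak p}
\newcommand{\m}{\mathfrak m}
\newcommand{\vp}{\varphi}
\newcommand{\bH}{\mathbf H}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hk}{\mathrm{Hk}}
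\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A Stickelberger theorem for shtukas]{A Stickelberger Theorem for Algebraic Cycles on Moduli of Shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue for $\GL_r$, over an arbitrary global function field, of the annihilation theorems of Stickelberger and Coates--Sinnott type. The Stickelberger element is replaced by the standard $L$-series with Hecke operators as coefficients, and it acts on the Chow groups of moduli of shtukas. Under a ramification condition at one place, we show that this series is a polynomial divisible by $\prod(1-u\Phi_i)$, where the $\Phi_i$ are the partial Frobenius operators. This yields vanishing theorems of the kind predicted by Beilinson and Parshin. For example, a cuspidal representation satisfying the condition can occur in the Chow groups of the generic fibre of Drinfeld's moduli stack only in codimension $r$, and only if its $L$-function has a multiple zero. Every cuspidal representation satisfies the condition after a twist by a Hecke character.
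\end{abstract}

\maketitle

\section{Introduction}

In \cite{DP}, Dodge and Popescu determine the Fitting ideals of the even $K$-groups attached to an abelian extension of global function fields. Their result descends from the theorems of Weil, Deligne--Tate \cite[Ch.~V]{Tate} and Greither--Popescu \cite{GP}, by which the equivariant $L$-function is a characteristic polynomial of Frobenius on a Picard $1$-motive. In this article we prove a theorem of the same nature for the $L$-functions of $\GL_r$, for which no $1$-motive is available.

We first recall the abelian result. Let $K/k$ be an abelian extension of global function fields with group $G$, let $\F_q$ be the field of constants of $k$, and let $S$ be a finite nonempty set of primes containing the ramified ones. Write $\Theta_S(u)=\prod_{v\notin S}(1-\sigma_v^{-1}u^{\deg v})^{-1}$.

\begin{theorem}[Dodge--Popescu]\label{abelian}
For every $n\geq 2$,
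$$\mathrm{Fit}_{\Z[G]}(K_{2n-1}(\cO_{K,S}))\cdot\Theta_S(q^{n-1})=\mathrm{Fit}_{\Z[G]}(K_{2n-2}(\cO_{K,S})).$$
\end{theorem}

The Langlands correspondence for $\GL_r$ is realized on moduli of shtukas \cite{Drinfeld,Laf02}, which have higher dimension. There a difficulty arises before any question about Fitting ideals. The groups that should be annihilated are not known to be finitely generated, and \'etale cohomology does not detect their uniquely divisible subgroups. What is expected is the following (see \cite{Geisser}).

\begin{conjecture}[Beilinson, Parshin]\label{BP}
Let $V$ be a smooth projective variety over $\F_q$. With rational coefficients, rational and numerical equivalence agree on $V$, and the higher Chow groups $\CH^d(V,n)$ vanish for $n>0$.
\end{conjecture}

Soul\'e \cite{Soule} showed that vanishing statements of this kind follow when Frobenius satisfies a suitable polynomial equation \emph{modulo rational equivalence}. Such equations are known for products of curves and abelian varieties, and more generally for finite-dimensional motives \cite{Kahn}. We will show that on moduli of shtukas the automorphic $L$-function itself gives such an equation.

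Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $\F_q$, with ring of ad\`eles $\A$. Fix integers $r,a\geq1$, and an effective divisor $D$ on $C$ in which some closed point $\p$ has multiplicity at least $2$. The group
$$N=\ker\big(\GL_r(\cO_D)\to\GL_r(\cO_{D-\p})\big)$$
is isomorphic to the additive group of $r\times r$ matrices over the residue field of $\p$. Through the trace pairing, each of its characters is also given by a matrix. We call the character \emph{nondegenerate} if this matrix is invertible.

Let $\widetilde\Lambda$ be either the generic point of $C^{2a}$, or the scheme obtained from $C^{2a}$ by removing the divisors $x_i\in v$, for all closed points $v$, and the divisors $x_i=x_{i'}^{q^e}$, for $i\neq i'$ and $e\geq0$. All our results hold for both choices. Let $\mc S$ be the stack of shtukas of rank $r$ and level $D$, with $a$ zeros and $a$ poles, over $\Lambda=\widetilde\Lambda/(\mathfrak S_a\times\mathfrak S_a)$.

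All Chow groups will have complex coefficients. For a smooth projective variety $V$ over $\F_q$, put
$$\bH^d(V)=\varprojlim_{\mc U}\CH^d(V\times\mc U),\qquad \bH^{d,n}=\varprojlim_{\mc U}\CH^d(\mc U,n)_{\rm pure},$$
where $\mc U$ runs over the quasi-compact open substacks of $\mc S$. The pure part is spanned by the classes that come from smooth projective varieties over $\F_q$ (Definition \ref{pure}). For $n=0$ it is the whole Chow group, and for $n>0$ Conjecture \ref{BP} predicts that it is zero.

These spaces carry commuting actions of $N$, of the spherical Hecke algebra $\T$ away from $D$, and of the coefficients of
$$P(u)=\prod_{i=1}^{2a}(1-u\Phi_i),$$
where $\Phi_i$ is the partial Frobenius operator of the $i$-th leg, normalized as in \S\ref{frobenius}. Our Stickelberger element is
$$\Theta(u)=\sum_{k\geq0}T_ku^k\in\T[[u]],$$
where $T_k$ is the sum over the sub-shtukas of colength $k$ prime to $D$. Here is the main theorem. It is proved in \S\ref{proof}.

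\begin{theorem}\label{main}
Let $\xi$ be a nondegenerate character of $N$, and let $M$ be the $\xi$-eigenspace in $\bH^d(V)$ or in $\bH^{d,n}$. Then, in $\End(M)[[u]]$,
$$\Theta(u)=P(u)\,Q(u),$$
where $Q(u)$ is a polynomial of degree at most $r(2g-2+\deg D)-a$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item[]
\item Suppose $a=1$. The theorem gives $\Theta(\Phi_1^{-1})M=0$, the analogue of the Stickelberger relation. It also gives more. On $\bH^{r,n}$ we have $\Phi_1=\Phi_2$ by Lemma \ref{product}, so the derivative $\Theta'(\Phi_1^{-1})$ annihilates $M$ as well.
\item Since $V$ is arbitrary, the relation holds for correspondences into $\mc S$. This is how we reach the higher Chow groups.
\end{enumerate}
\end{remark}

Now let $\pi$ be a unitary cuspidal automorphic representation of $\GL_r(\A)$, and let $K_D$ be the principal congruence subgroup of level $D$. We assume:
\begin{equation}\tag{$*$}
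\text{the nondegenerate character $\xi$ of $N$ occurs in $\pi^{K_D}$.}
\end{equation}
Let $\m_\pi\subset\T$ be the maximal ideal of $\pi$. Let $L(\pi,u)\in\C[u]$ be the complete standard $L$-function, normalized so that its inverse roots have absolute value $q^{r/2}$ (see \S\ref{Lfunctions}). The application to $\pi$ is a short deduction from Theorem \ref{main}.

\begin{theorem}\label{automorphic}
Assume $(*)$, and let $M$ be the $\xi$-eigenspace in $\bH^{d,n}$.
\begin{enumerate}
\item If a nonzero $z\in M$ is killed by $\m_\pi$ and satisfies $P(u)z=p(u)z$ with $p\in\C[u]$, then $p(u)$ divides $L(\pi,u)$.
\item If $M_{\m_\pi}\neq0$, then $d=ar$, and $L(\pi,u)$ is divisible by a polynomial $\prod_{i=1}^{2a}(1-\alpha_iu)$ of degree $2a$ with $\alpha_1\cdots\alpha_a=\alpha_{a+1}\cdots\alpha_{2a}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $P^\vee(u)=\prod_i(1-uq^r\Phi_i^{-1})$, and let $\Theta^\vee$ be the image of $\Theta$ under the involution of $\T$ induced by inversion. By Theorem \ref{main} and Lemma \ref{duality}, both $\Theta/P$ and $\Theta^\vee/P^\vee$ act on $M$ as polynomials.

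Let $R\subset\End(M)$ be a commutative algebra containing the image of $\T$ and the coefficients of $P$ and $P^\vee$. Suppose that $\rho:R\to\C$ is a homomorphism of $\C$-algebras which kills $\m_\pi$. Write $\rho(P)=\prod(1-\alpha_iu)$. The $\alpha_i$ are nonzero, and $\rho(P^\vee)=\prod(1-q^r\alpha_i^{-1}u)$. These two polynomials divide the $D$-incomplete functions $L^D(\pi,u)$ and $L^D(\pi^\vee,u)$, respectively. By Proposition \ref{RH}, both $|\alpha_i|$ and $|q^r\alpha_i^{-1}|$ are at most $q^{r/2}$. Hence $|\alpha_i|=q^{r/2}$. So $\rho(P)$ is prime to the inverse Euler factors at $D$, and it divides $L(\pi,u)$.

For (1), take the smallest such $R$, and let $\rho$ be its character on $\C z$.

For (2), factor $P=P_+P_-$ and $P^\vee=P^\vee_+P^\vee_-$ according as $i\leq a$ or $i>a$. Let $R$ be generated by the coefficients of these four polynomials over the image $\overline\T$ of $\T$. After reversing the order of the coefficients, each of the four is a monic factor of a monic polynomial over $\overline\T$. Therefore $R$ is integral over $\overline\T$. As $M_{\m_\pi}\neq0$, the character of $\T$ given by $\pi$ factors through $\overline\T$, and so it extends to a homomorphism $\rho:R\to\C$. Lemma \ref{product} gives $\alpha_1\cdots\alpha_a=q^{d-ar}\alpha_{a+1}\cdots\alpha_{2a}$. Taking absolute values, we find $d=ar$.
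\end{proof}

For the stacks of Drinfeld and L.~Lafforgue this reads as follows.

\begin{corollary}\label{twolegs}
Assume $(*)$ and let $a=1$. Then $(\bH^{d,n})^\xi_{\m_\pi}=0$ for all $d\neq r$ and all $n\geq0$. If the zeros of $L(\pi,u)$ are simple, the same is true for $d=r$.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item[]
\item Every cuspidal $\pi$ satisfies $(*)$ after a twist. Indeed, suppose that $\pi^{K_{D-\p}}\neq0$. Let $\chi$ be a Hecke character of finite order which has conductor at most $D$, but not at most $D-\p$. Then $\pi\otimes\chi$ satisfies $(*)$, with $\xi$ given by a scalar matrix.
\item Passing to $K_D$-invariants and to $\xi$-eigenspaces is exact. So in the cases covered by the corollary, $\pi$ is not even a subquotient of $\varinjlim_D\bH^{d,n}$.
\item By Theorem \ref{automorphic}(1), a nonzero $\pi$-eigencycle on which every $\Phi_i$ acts by $q^{r/2}$ forces $L(\pi,u)$ to vanish to order at least $2a$ at the central point. This is a form of the inequality between algebraic and analytic rank. It applies even if the cycle is homologically trivial.
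\item We do not prove Conjecture \ref{BP} for moduli of shtukas in full. Our method needs $(*)$, and we do not exclude maximal ideals of $\T$ that are not automorphic. We also ignore torsion, so we obtain no formula for integral Fitting ideals.
\end{enumerate}
\end{remark}

We close with the relation to earlier work. Yun--Zhang \cite{YZ}, Liu--Wang \cite{LW} and Wang \cite{Wang} relate special cycles on shtukas to derivatives of $L$-functions, through their cohomology classes. Feng--Khan \cite{FK} prove a modularity theorem for special cycles in the Chow group of the generic fibre. Theorem \ref{main} concerns arbitrary cycles. Motives of shtukas are constructed in \cite{RS}, and cases of the Beilinson--Bloch conjecture for other varieties over function fields are proved in \cite{Broe}. Explicit rational equivalences among Frobenius correspondences in rank one go back to Anderson \cite{Anderson}.

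Our proof combines two known ideas. The first is to create legs, apply a partial Frobenius, and annihilate the legs again. V.~Lafforgue \cite[\S\S6--7]{VLaf} does this at a single closed point to prove the local Eichler--Shimura relation in cohomology; see also \cite{XZ}. We create many legs and let them move over the whole curve. The second idea is that averaging over modifications of large degree should give zero, as in the vanishing theorems of Deligne, Frenkel--Gaitsgory--Vilonen \cite{FGV} and Gaitsgory \cite{Gaitsgory}. We prove a version of this for Chow groups (Theorem \ref{vanishing}), by a geometric form of the Poisson summation of Godement--Jacquet \cite{GJ}.

\section{Algebraic Background}

This section fixes our conventions for cycles and proves two general lemmas.

\subsection{Chow Groups of Quotient Stacks}

A quotient stack will mean the quotient of an algebraic space of finite type over $\F_q$ by a linear algebraic group. Quasi-compact open substacks of the stack of vector bundles on $C$ are of this kind. So is any stack that is representable and of finite type over a quotient stack.

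We use the Chow groups and higher Chow groups of \cite{EG}, tensored with $\C$. The Chow groups have flat pullback, projective pushforward, the localization sequence, and refined Gysin maps for representable morphisms between smooth stacks, with the compatibilities of \cite[Ch.~6]{Fulton}. On a Deligne--Mumford stack they are the groups of cycles modulo rational equivalence \cite{Vistoli}. For a stack over $\Lambda$ we take the direct limit over the open neighbourhoods of $\Lambda$.

\begin{definition}\label{pure}
For a quasi-compact open $\mc U\subset\mc S$, let $\CH^d(\mc U,n)_{\rm pure}$ be the subspace of $\CH^d(\mc U,n)$ spanned by the classes
$$\Gamma_*(y)=\mathrm{pr}_{2*}(\Gamma\cdot\mathrm{pr}_1^*y),$$
where $V$ is smooth and projective over $\F_q$, $y\in\CH^*(V,n)$ and $\Gamma\in\CH^*(V\times\mc U)$.
\end{definition}

Pure classes are preserved by restriction to open substacks, and by pullback and pushforward along finite flat maps.

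\begin{lemma}\label{fibres}
Let $\mc X\to\mc B$ be an affine morphism of quotient stacks. Let a finite abelian group $N$ act on $\mc X$ over $\mc B$, and let $\xi$ be a character of $N$. If $\CH^*(\mc X_b)^\xi=0$ for every geometric point $b$ of $\mc B$, then $\CH^*(\mc X)^\xi=0$.
\end{lemma}

\begin{proof}
In any given degree, the Chow group is computed after base change to an open subset of a vector bundle over $\mc B$ which is an algebraic space. So we may assume that $\mc B$ is an algebraic space. Chow groups with complex coefficients inject under algebraic field extensions. Hence the hypothesis also holds for the fibre over the generic point of each integral closed subspace of $\mc B$. The lemma follows from the localization sequence by Noetherian induction.
\end{proof}

\subsection{Additive Polynomials}

Let $L$ be an algebraically closed field containing $\F_q$. The next lemma is a case of Serre duality for unipotent groups.

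\begin{lemma}\label{additive}
Let $E,E'$ be finite-dimensional $L$-vector spaces. Let $h=h_0+h_1:E\to E'$, where $h_0$ is linear and $h_1$ is $q$-semilinear. Let $A=\ker h$, viewed as a reduced algebraic group. Let $\lambda:A\to\F_q$ be an $\F_q$-linear map which vanishes on the identity component $A^0$. Then there is a linear form $\eta$ on $E'$ such that
$$\eta(h_1(x))=-\eta(h_0(x))^q\quad(x\in E),\qquad\lambda(x)=\eta(h_0(x))\quad(x\in A).$$
\end{lemma}

\begin{proof}
Call a function on $E$ or $E'$ a $q$-polynomial if it is a finite sum of $q^i$-th powers of linear forms, with $i\in\Z$. In one variable these form a left and right Euclidean ring under composition. So $h$ becomes diagonal after invertible $q$-polynomial changes of coordinates. This reduces the next two assertions to the case of one variable, where they follow from interpolation and division. First, $\lambda$ extends to a $q$-polynomial $f$ on $E$. Second, a $q$-polynomial which vanishes on $A$ has the form $k\circ h$, for a $q$-polynomial $k$ on $E'$.

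In particular $f-f^q=k\circ h$. We can write $k=\eta+k_1-k_1^q$ with $\eta$ linear. Replacing $f$ by $f-k_1\circ h$, which does not change $f|_A$, we obtain
$$f-f^q=\eta\circ h_0+\eta\circ h_1.$$
The right side has terms of degrees $1$ and $q$ only. Comparing the terms of lowest and highest degree shows that $f$ is linear. Thus $f=\eta\circ h_0$ and $-f^q=\eta\circ h_1$.
\end{proof}

\section{Shtukas, Hecke operators and $L$-functions}

Here we define the objects which appear in Theorem \ref{main}. The basic references are \cite{Drinfeld}, \cite[Ch.~I]{Laf97} and \cite[\S\S2--3]{VLaf}.

Let $S$ be an $\F_q$-scheme. A bundle will mean a vector bundle of rank $r$ on $C\times S$, and a superscript $\tau$ denotes pullback by $\mathrm{id}\times\mathrm{Frob}_S$. On divisors, $\tau$ takes the graph of a point $x\in C(S)$ to the graph of its Frobenius image $x^q$. An inclusion of bundles of colength $m$ is a map whose determinant cuts out a relative divisor of degree $m$. We call this the divisor of the inclusion. The subsheaves of colength $m$ of a given bundle are parametrized by a Quot scheme, which is smooth and projective of relative dimension $mr$. By duality, the same holds for the bundles containing a given bundle with colength $m$.

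A level structure on $\E$ is an isomorphism $\psi:\E|_D\to\cO_D^r$. The stack $\Bun_D$ of pairs $(\E,\psi)$ is smooth.

\subsection{Shtukas and partial Frobenius operators}\label{frobenius}

Let $U$ be the open subset of $(C\setminus D)^{(a)}\times(C\setminus D)^{(a)}$ formed by the pairs of disjoint reduced divisors. A shtuka with zeros $X$ and poles $Y$, where $(X,Y)\in U(S)$, is a triple $(\E,\psi,\alpha)$ such that:
\begin{itemize}
\item $(\E,\psi)\in\Bun_D(S)$;
\item $\alpha:\E^\tau\dashrightarrow\E$ is an isomorphism away from $X+Y$, and $\psi\alpha=\psi^\tau$;
\item near $X$ the map $\alpha$ is an inclusion with divisor $X$, and near $Y$ the map $\alpha^{-1}$ is an inclusion with divisor $Y$.
\end{itemize}
Shtukas form a smooth Deligne--Mumford stack $\Sht_D$, locally of finite type and of dimension $2ar$ over $\F_q$. The group $N$ acts on it by $\psi\mapsto\nu\psi$. We set
$$\mc S=\Sht_D\times_U\Lambda,\qquad\widetilde{\mc S}=\Sht_D\times_U\widetilde\Lambda.$$
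On $\widetilde{\mc S}$ we write $X=x_1+\dots+x_a$ and $Y=x_{a+1}+\dots+x_{2a}$. At each geometric point of $\widetilde\Lambda$, the legs $x_i$ lie in $2a$ distinct infinite orbits of the bijection $x\mapsto x^q$.

The partial Frobenius $F_i:\widetilde{\mc S}\to\widetilde{\mc S}$ replaces $\E$ by $\alpha(\E^\tau)$ near $x_i$ and leaves it unchanged elsewhere. It moves the leg $x_i$ to $x_i^q$. We have $F_i\E\subset\E$ for $i\leq a$, and $\E\subset F_i\E$ for $i>a$. The $F_i$ commute, and their product is the absolute $q$-Frobenius. They are therefore finite flat universal homeomorphisms. Permutations of the legs and the duality $\E\mapsto\E^\vee$ show that they all have the same degree, which must be $q^r$. On cycles we define
$$\Phi_i=F_i^*\quad(i\leq a),\qquad\Phi_i=F_{i*}=q^r(F_i^*)^{-1}\quad(i>a).$$
The cycle groups of $\mc S$ are the $\mathfrak S_a\times\mathfrak S_a$-invariants in those of $\widetilde{\mc S}$. So every polynomial in the $\Phi_i^{\pm1}$ which is invariant under this group acts on $\bH^d(V)$ and on $\bH^{d,n}$.

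\begin{lemma}\label{product}
On $\bH^{d,n}$ we have $\Phi_1\cdots\Phi_a=q^{d-ar}\,\Phi_{a+1}\cdots\Phi_{2a}$.
\end{lemma}

\begin{proof}
The absolute $q$-Frobenius acts by $q^d$ on the higher Chow groups of codimension $d$ of a smooth $\F_q$-variety (see \cite{GL}). Thus $\prod_iF_i^*=q^d$.
\end{proof}

\subsection{The $L$-functions}\label{Lfunctions}

Over $\Lambda$ the legs avoid all closed points of $C$, and $\GL_r(\A)$ acts on the right on the tower of the stacks $\mc S$ as $D$ varies. An integral matrix $\gamma$ replaces $\E$ by the subsheaf whose completion is $\psi^{-1}(\gamma\widehat\cO^r)$, and $\psi$ by $\gamma^{-1}\psi$. This action commutes with the $F_i$. Pullback of cycles gives the action of $\T$.

Let $T_k\in\T$ be the characteristic function of the integral matrices away from $D$ whose determinant has degree $k$. Let $\mc H_k$ be the stack of inclusions $\E_1\subset\E_0$ of colength $k$ between objects of $\widetilde{\mc S}$ with the same legs, compatible with $\alpha$ and $\psi$. The two projections $\mathrm{pr}_0,\mathrm{pr}_1:\mc H_k\to\widetilde{\mc S}$ are finite \'etale, and $T_k$ acts as $\mathrm{pr}_{0*}\mathrm{pr}_1^*$.

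\begin{lemma}\label{duality}
The involution $(\E,\psi,\alpha)\mapsto(\E^\vee,{}^t\psi^{-1},{}^t\alpha^{-1})$ of $\mc S$ exchanges $P$ with $P^\vee$ and $\Theta$ with $\Theta^\vee$. It permutes the eigenspaces of the nondegenerate characters of $N$.
\end{lemma}

\begin{proof}
The involution commutes with the partial Frobenius at each leg, exchanges zeros with poles, and reverses inclusions. It replaces the matrix $\beta$ of a character of $N$ by $-{}^t\beta$.
\end{proof}

For a unitary cuspidal representation $\pi$, let $L(\pi,u)=\prod_vL(\pi_v,u)$ be the standard $L$-function of \cite{GJ} evaluated at $s-(r-1)/2$, where $u=q^{-s}$. Let $L^D(\pi,u)$ be the product over $v\notin D$.

\begin{proposition}\label{RH}
Assume $(*)$.
\begin{enumerate}
\item The series $\Theta(u)$ and $\Theta^\vee(u)$ act on $\pi^{K_D}$ by $L^D(\pi,u)$ and $L^D(\pi^\vee,u)$.
\item $L(\pi,u)$ is a polynomial, and its inverse roots have absolute value $q^{r/2}$.
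\item For every $v$, the inverse roots of the polynomial $L(\pi_v,u)^{-1}$ have absolute value at most $q^{(r-1)/2}$.
\end{enumerate}
Parts (2) and (3) also hold for $\pi^\vee$.
\end{proposition}

\begin{proof}
Part (1) is the unramified computation of \cite{GJ}. By $(*)$, $\pi$ is not an unramified character, so \cite{GJ} also shows that $L(\pi,u)$ is a polynomial. The rest follows from the Riemann hypothesis for $\pi$ and the temperedness of the $\pi_v$, for which see \cite[Th\'eor\`eme VI.10]{Laf02}.
\end{proof}

\section{Shtukas with many legs}

The coefficients of $\Theta/P$ will factor through the Chow groups of a stack of shtukas with $m$ zeros and $m$ poles. Its legs may collide, and they may pass through $D$. We show that this stack is smooth, and that for large $m$ its Chow groups contain no nondegenerate character of $N$.

\subsection{Smoothness}

Let $\Hk_m$ be the stack of tuples $(\E,\psi,\G,j)$, where $(\E,\psi)\in\Bun_D$ and $j:\G\to\E$ is an inclusion of colength $m$. It is smooth and projective over $\Bun_D$.

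\begin{definition}
Let $\mc W_m^+$ be the stack of tuples $(\E,\psi,\G,j,\vp)$, where $(\E,\psi,\G,j)\in\Hk_m$ and $\vp:\G\to\E^\tau$ is any homomorphism such that
$$\psi\circ j=\psi^\tau\circ\vp\quad\text{on }\G|_D.$$
Let $\mc W_m\subset\mc W_m^+$ be the open substack where $\vp$ is an inclusion. The group $N$ acts on both through $\psi$.
\end{definition}

Let $\mc N$ be the stack of bundles $\G$ with an \emph{arbitrary} linear map $\G|_D\to\cO_D^r$. It is smooth, and $\Bun_D$ is dense and open in it.

\begin{lemma}\label{small}
The morphism $\Hk_m\to\mc N$, $(\E,\psi,\G,j)\mapsto(\G,\psi j)$, is representable and smooth of relative dimension $mr$.
\end{lemma}

\begin{proof}
An automorphism of $\E$ which is trivial on $\G$ is trivial, so the morphism is representable. Let $R'\to R$ be a surjection of Artinian local rings. Suppose we are given a point of $\Hk_m(R)$ and a lift $(\G',\theta')$ of $(\G,\psi j)$ to $R'$. Choose an affine open subset of $C_R$ which contains $D$ and the divisor of $j$, and on which $\G'$ and $\E$ are free. After shrinking it, we can choose the basis of $\E$ so that it induces $\psi$. Then $j$ is a matrix congruent to $\psi j$ modulo $D$. Lift it to a matrix $j'$ over $R'$ which is congruent to $\theta'$ modulo $D$. Now use $j'$ to glue $\cO^r$ on the chosen open set to $\G'$ on the complement of the divisor of $j$. This gives the required point of $\Hk_m(R')$. The relative dimension is $mr$ because $\dim\mc N=\dim\Bun_D$.
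\end{proof}

\begin{proposition}\label{smooth}
The stack $\mc W_m$ is a smooth Deligne--Mumford stack of dimension $2mr$.
\end{proposition}

\begin{proof}
By Lemma \ref{small}, each of the two projections $\Hk_m\times_{\mc N}\Hk_m\to\Bun_D$ is representable and smooth of relative dimension $2mr$. The stack $\mc W_m$ is the pullback of $\Hk_m\times_{\mc N}\Hk_m$ along the graph of Frobenius $\Bun_D\to\Bun_D\times\Bun_D$. Since Frobenius has zero differential, the pullback is transversal, and its tangent complex is the relative tangent bundle of the second projection. (This is the usual argument; compare \cite[I.2]{Laf97}.)
\end{proof}

\subsection{Vanishing of Chow groups}

Fix a quasi-compact open substack $\mc B_0$ of the stack of bundles. From now on $\mc W_m$ and $\mc W_m^+$ denote the open parts where $\E\in\mc B_0$. They are quotient stacks. It is important that the bound in the next theorem does not depend on $\mc B_0$.

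\begin{theorem}\label{vanishing}
Let $\xi$ be nondegenerate and let $m>r(2g-2+\deg D)$. Then $\CH^*(V\times\mc W_m)^\xi=0$ for every variety $V$ over $\F_q$.
\end{theorem}

\begin{proof}
Restriction to an open substack is surjective on Chow groups, so we may replace $\mc W_m$ by $\mc W_m^+$.

Put $D'=D-\p$ and $I=\cO(-D')|_\p$, and let $\omega$ be the canonical bundle of $C$. We have $N=1+M_r(I)$ and
$$\xi(1+B)=e(\lambda(B)),\qquad\lambda(B)=\Res\tr(B\beta).$$
Here $e$ is a nontrivial additive character of $\F_q$, $\Res:\omega(\p)|_\p\to\F_q$ is the residue followed by the trace, and $\beta\in M_r(\omega(D)|_\p)$ is invertible.

We apply Lemma \ref{fibres} to the $N$-invariant affine morphism on $V\times\mc W_m^+$ which records the point of $V$ and the data $(\E,\psi|_{D'},\G,j,\vp|_{D'})$. Consider a nonempty fibre over an algebraically closed field $L$, and fix a point $(\psi_0,\vp_0)$ of it. Every other point has the form $(\psi_0+y,\vp_0+w)$, where
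$$y\in\Hom(\E|_\p,I^r_L),\qquad w\in H^0(C_L,\G^\vee\otimes\E^\tau(-D')).$$
Since $D'\geq\p$, the map $\psi_0+y$ is always invertible, and $y^\tau w$ vanishes on $D$. So the fibre, with its reduced structure, is the kernel $A$ of
$$h(y,w)=(yj-\psi_0^\tau w)-y^\tau\vp_0\ \in\ \Hom(\G|_\p,I_L^r).$$
The term in parentheses is linear, and the last term is $q$-semilinear. An element $1+B$ of $N$ acts on $A$ as translation by $(B\psi_0,0)$. In this way we regard $N$ as an $\F_q$-subspace of $A$.

The components of $A$ are affine spaces, so $\CH^*(A)$ is the space of functions on $A/A^0$. It remains to show that $\xi$ is nontrivial on $N\cap A^0$.

Suppose that it is trivial there. Then $\lambda$ vanishes on the $\F_q$-subspace $N\cap A^0$, and so it extends to an $\F_q$-linear form on $A/A^0$. Let $\eta$ be the linear form given by Lemma \ref{additive}. We can write $\eta(f)=\Res\tr(f\gamma)$ with $\gamma\in\Hom(\cO^r,\G\otimes\omega(D))|_\p$. Setting $y=0$ in the first identity of that lemma gives
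$$\Res\tr(w\,\gamma\psi_0^\tau)=0\qquad\text{for all }w\in H^0(C_L,\G^\vee\otimes\E^\tau(-D')).$$
By Serre duality, $\gamma\psi_0^\tau$ is therefore the restriction to $\p$ of a global homomorphism
$$\E^\tau\longrightarrow\G\otimes\omega(D).$$
Its determinant is a section of a line bundle of degree $r(2g-2+\deg D)-m<0$. Hence $\det\gamma=0$.

The second identity of Lemma \ref{additive} says that $\Res\tr(B\beta)=\Res\tr(B\psi_0j\gamma)$ for all $B\in M_r(I)$. These $B$ span $M_r(I_L)$ over $L$, so $\beta=\psi_0j\gamma$. This contradicts the invertibility of $\beta$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{Creation and annihilation of legs}

Fix $m\geq a$ and write $\mc W=\mc W_m$. We will construct a diagram
$$\Sht_D\xleftarrow{\ s\ }\mc C^\circ\subset\mc C\xrightarrow{\ c\ }\mc W\xleftarrow{\ b\ }\mc A\xrightarrow{\ t\ }\Sht_D.$$

A point of $\mc C$ is a point $(\E,\psi,\G,j,\vp)$ of $\mc W$, together with subsheaves $\cF\subset\cF^\sharp\subset\E$ of colengths $m$ and $m-a$ in $\E$, such that
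$$\vp(\G)=\cF^\tau,\qquad j(\G)\subset\cF^\sharp.$$
These are closed conditions on a product of Quot schemes, so the forgetful map $c$ is projective. We identify $\G$ with $\cF^\tau$ by means of $\vp$. Let $X_\cF$ and $Y_\cF$ be the divisors of $j:\cF^\tau\to\cF^\sharp$ and of $\cF\subset\cF^\sharp$. Both have degree $a$.

Let $\mc C'\subset\mc C$ be the open substack where $(X_\cF,Y_\cF)\in U$. Let $\mc C^\circ\subset\mc C'$ be the open substack where, in addition, $\cF=\E$ along $D$. On $\mc C^\circ$, the bundle $\cF$ with the structures induced by $\psi$ and $j$ is a shtuka. This defines $s$.

\begin{lemma}\label{creation}
The map $s$ is smooth of relative dimension $(m-a)r$, and $\mc C^\circ$ is closed in $\mc C'$.
\end{lemma}

\begin{proof}
A shtuka $(\cF,\psi,\alpha)$ determines $\cF^\sharp=\cF+\alpha(\cF^\tau)$. A point of $\mc C^\circ$ above it is a bundle $\E\in\mc B_0$ which contains $\cF^\sharp$ with colength $m-a$ and agrees with it along $D$. This proves the first claim.

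On $\mc C'$, the map $j$ gives an isomorphism $\cF^\tau|_D\to\cF|_D$ which identifies $(\psi|_\cF)^\tau$ with $\psi|_\cF$. Locally on the base $S$, let $f\in\cO_S$ be the norm of $\det(\psi|_\cF)$ from $D\times S$ to $S$. Then $f^q=\varepsilon f$ for a unit $\varepsilon$. Hence the locus where $f$ is invertible, which is $\mc C^\circ$, is open and closed.
\end{proof}

A point of $\mc A$ is a shtuka $(\E,\psi,\alpha)$ with $\E\in\mc B_0$, together with a subsheaf $\G$ of colength $m-a$ in $\E^\flat=\E\cap\alpha(\E^\tau)$. The map $t$ forgets $\G$. It is smooth and projective of relative dimension $(m-a)r$ over the part of $\Sht_D$ lying above $\mc B_0$. To define $b$, we take for $j$ the inclusion $\G\subset\E$ and put $\vp=\alpha^{-1}j$. All maps in the diagram are $N$-equivariant.

\subsection{The intersection}

Put
$$\mc I=\widetilde{\mc S}\times_{\Sht_D}\mc A\times_{\mc W}\mc C,$$
and let $\mc I^\circ\subset\mc I$ be the inverse image of $\mc C^\circ$. Let $\Sigma_m$ be the set of tuples $(k,e_1,\dots,e_{2a})$ of nonnegative integers with sum $m$ such that $e_i\geq1$ for all $i>a$. Write $F_+^e=\prod_{i\leq a}F_i^{e_i}$ and $F_-^e=\prod_{i>a}F_i^{e_i}$.

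Given $(k,e)\in\Sigma_m$ and a point $\E_1\subset\E_0$ of $\mc H_k$, we form the chain
\begin{equation}\label{chain}
\cF:=F_+^e\E_1\ \subset\ \E_1\ \subset\ \E_0\ \subset\ F_-^e\E_0=:\E.
\end{equation}
We restrict $\mc H_k$ to the open part $\mc H_{k,e}$ where $\E\in\mc B_0$. Near a pole of $\E$ we have $\alpha(\cF^\tau)=\cF=\E$, because the corresponding $e_i$ is positive. Hence $\alpha(\cF^\tau)\subset\E^\flat$ everywhere. Taking $\G=\alpha(\cF^\tau)$ and $\cF^\sharp=\cF+\G$, we obtain a morphism $\mc H_{k,e}\to\mc I^\circ$.

\begin{proposition}\label{intersection}
\begin{enumerate}
\item[]
\item The image of $\mc I$ in $\mc C$ lies in $\mc C'$.
\item The maps $b$ and $c$ are transversal at every point of $\mc I^\circ$.
\item The morphism $\coprod_{(k,e)\in\Sigma_m}\mc H_{k,e}\to\mc I^\circ$ is an isomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Take a point of $\mc I$ over an algebraically closed field $L$. Let $x_1,\dots,x_{2a}$ be the legs of $\E$, and let $\Delta$ be the divisor of $\cF\subset\E$. Taking the determinant of $j=\alpha\vp$, we get
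\begin{equation}\label{divisors}
X_\cF-Y_\cF=X-Y+\Delta^\tau-\Delta.
\end{equation}
The divisor $\Delta^\tau-\Delta$ has degree zero on each Frobenius orbit in $C(L)$. So $X_\cF$ meets the orbit of each of $x_1,\dots,x_a$, and $Y_\cF$ meets the orbit of each of $x_{a+1},\dots,x_{2a}$. These orbits are distinct, and $X_\cF$ and $Y_\cF$ are effective of degree $a$. Therefore $X_\cF+Y_\cF$ consists of exactly one point of each of the $2a$ orbits. The orbits are infinite, so they miss $D$. This proves (1).

Equation \eqref{divisors} also determines the effective divisor $\Delta$ on every infinite orbit. We find
\begin{equation}\label{delta}
\Delta=\Delta_0+\sum_{i\leq a}\ \sum_{0\leq l<e_i}x_i^{q^l}+\sum_{i>a}\ \sum_{1\leq l\leq e_i}x_i^{q^{-l}},
\end{equation}
where $e_i\geq0$ and $\Delta_0$ is effective and defined over $\F_q$. Moreover,
$$X_\cF=\sum_{i\leq a}x_i^{q^{e_i}},\qquad Y_\cF=\sum_{i>a}x_i^{q^{-e_i}}.$$
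The divisor of $j:\G\to\E$ is $X-Y+\Delta^\tau$. It is effective, so $e_i\geq1$ for $i>a$. Thus $(k,e)\in\Sigma_m$, where $k=\deg\Delta_0$.

(2) Now let the point lie in $\mc I^\circ$. The stacks $\mc C^\circ$, $\mc A$ and $\mc W$ are smooth. In any deformation over $L[\epsilon]/(\epsilon^2)$, an object with a superscript $\tau$ stays constant. Recording the subsheaf $\vp(\G)\subset\E^\tau$ therefore gives a linear map on the tangent space,
$$\kappa:T\mc W\longrightarrow\Hom(\G,\E^\tau/\vp(\G)).$$
It suffices to show that $\kappa\circ db$ is surjective and that the image of $dc$ contains $\ker\kappa$.

Identify $\E^\tau$ with its image under $\alpha$. The quotients $\E^\tau/\E^\flat$ and $\E^\flat/\G$ have divisors $Y$ and $\Delta^\tau-Y$, which are disjoint by \eqref{delta}. So every deformation of $\G\subset\E^\tau$ extends to a deformation of $\G\subset\E^\flat\subset\E^\tau$. Lift the inclusion $\E^\flat\subset\E$ in any way, and define the deformed level structure by $\psi\alpha=\psi^\tau$. The result is a tangent vector to $\mc A$ with the prescribed image under $\kappa\circ db$.

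Next take a vector in $\ker\kappa$. The quotients $\cF^\sharp/j(\G)$ and $\E/\cF^\sharp$ have divisors $X_\cF$ and $\Delta-Y_\cF$, which are again disjoint by \eqref{delta}. So the given deformation of $j(\G)\subset\E$ determines a deformation of $\cF^\sharp$ between them. Lift $\cF\subset\cF^\sharp$ in any way. The condition $\vp(\G)=\cF^\tau$ persists, because both sides are constant. We obtain a tangent vector to $\mc C^\circ$ which maps to the given vector.

(3) We first check surjectivity on geometric points. With notation as in (1), let $\E_0$ agree with $\cF$ on the orbits of the poles and with $\E$ elsewhere. Let $\E_1$ agree with $\E$ on the orbits of the zeros and with $\cF$ elsewhere. Since the orbits are stable under $\tau$, these are shtukas with the same legs. The inclusion $\E_1\subset\E_0$ has divisor $\Delta_0$, which is prime to $D$ at a point of $\mc I^\circ$.

Let $i\leq a$ and $e_i\geq1$. The point $x_i$ is not a leg of $\cF$ and does not occur in $\Delta^\tau$. So near $x_i$ we have $\cF=\alpha(\cF^\tau)=\alpha(\E_1^\tau)$, and hence $\cF\subset F_i\E_1$. Repeating this argument gives $\cF=F_+^e\E_1$. Similarly, for $i>a$, near the pole $x_i^{q^{-e_i}}$ of $\E_0$ we have $\E=\alpha(\E^\tau)=\alpha(\E_0^\tau)$. Hence $F_i\E_0\subset\E$, and repetition gives $\E=F_-^e\E_0$. So the point comes from $\mc H_{k,e}$, for a unique $(k,e)$.

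Over any base, the three successive quotients in \eqref{chain} have disjoint supports. So $\E_0$ and $\E_1$ can be recovered from $\cF\subset\E$, and our morphism is a monomorphism. It is finite, because its source is finite and its target is separated over the part of $\widetilde{\mc S}$ above $\mc B_0$. It is therefore a surjective closed immersion. By (2), $\mc I^\circ$ is reduced, and so the morphism is an isomorphism.
\end{proof}

\subsection{End of the proof}

Put
$$R_m=\sum_{(k,e)\in\Sigma_m}T_k\prod_{i=1}^{2a}\Phi_i^{e_i}.$$
This operator is zero for $m<a$. Summing the geometric series gives
\begin{equation}\label{series}
\sum_{m\geq0}R_mu^m=u^a\,\Phi_{a+1}\cdots\Phi_{2a}\cdot\frac{\Theta(u)}{P(u)}.
\end{equation}
The operator $\Phi_{a+1}\cdots\Phi_{2a}$ is invertible. So we must prove that $R_m$ annihilates $M$ whenever $m\geq a$ and $m>r(2g-2+\deg D)$.

First let $z\in\bH^d(V)^\xi$. We multiply every stack by $V$ and omit this factor from the notation. It suffices to show that $R_mz$ vanishes on the part $\mc U$ of $\mc S$ above $\mc B_0$, since $\mc B_0$ is arbitrary.

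The open substack $s(\mc C^\circ)$ of $\Sht_D$ is quasi-compact and stable under $N$. On its restriction to $\Lambda$, represent $z$ by a cycle which transforms by $\xi$. Take the closure of this cycle in $s(\mc C^\circ)$, pull it back by $s$, and let $\overline z$ be the closure of the result in $\mc C$. Then $c_*\overline z\in\CH^*(\mc W)^\xi$. By Theorem \ref{vanishing}, $c_*\overline z=0$. As $\mc W$ and $\mc A$ are smooth, we may pull back by $b$, and we obtain
\begin{equation}\label{zero}
t_*b^*c_*\overline z=0.
\end{equation}

On the other hand, $b^*c_*\overline z$ is the pushforward of the refined Gysin class $b^!\overline z$ on $\mc A\times_{\mc W}\mc C$. By Proposition \ref{intersection}(1), the restriction of this class to $\mc I$ depends only on $\overline z|_{\mc C'}$. By Lemma \ref{creation}, the latter cycle is zero outside $\mc C^\circ$. By transversality, the restriction of $b^!\overline z$ to $\mc I$ is therefore the pullback of $z$ to $\mc I^\circ$, extended by zero. Proposition \ref{intersection}(3) and \eqref{chain} now show that, on the inverse image of $\mc U$ in $\widetilde{\mc S}$,
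$$t_*b^*c_*\overline z=\sum_{(k,e)\in\Sigma_m}(F_-^e)_*\,\mathrm{pr}_{0*}\,\mathrm{pr}_1^*\,(F_+^e)^*z=R_mz.$$
Pullback from $\mc S$ to $\widetilde{\mc S}$ is injective, so \eqref{zero} gives $(R_mz)|_{\mc U}=0$. This proves the theorem for $\bH^d(V)$.

The argument used only the restriction of $z$ to $\mc U'=s(\mc C^\circ)\times_U\Lambda$. So it shows that the map
$$R_m:\CH^*(V\times\mc U')^\xi\longrightarrow\CH^*(V\times\mc U)$$
is zero for every $V$. Now let $z\in(\bH^{d,n})^\xi$. By Definition \ref{pure}, $z|_{\mc U'}$ is a finite sum of classes $\Gamma_*(y)$. After applying the idempotent of $\xi$, we may assume that each $\Gamma$ transforms by $\xi$. The operator $R_m$ is built from finite flat pullbacks and pushforwards, so
$$(R_mz)|_{\mc U}=\sum(R_m\Gamma)_*(y)=0.$$
This completes the proof of Theorem \ref{main}, and with it the proofs of Theorem \ref{automorphic} and Corollary \ref{twolegs}. \hfill$\square$

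\end{document}
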